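# The spherical Cantor–Lebesgue theorem on sets of positive measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every dimension there is an exponent $p>2$ for which the $L^p$ and $L^2$ norms are uniformly equivalent on trigonometric polynomials with frequencies on a sphere. We deduce that if a multiple trigonometric series converges spherically on a set of positive measure, then the $\ell^2$ norms of its coefficients on spheres tend to zero. This extends to all dimensions the planar theorem of Cooke and Zygmund, and removes the Baire category hypothesis from a theorem of Connes. The $L^p$ bound holds for all finite subsets of a compact hypersurface with definite second fundamental form. Its proof also gives a periodic Strichartz inequality with no loss of derivatives.

## 1. Introduction and summary of results

Let $d\ge2$, and give $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$ its normalized Lebesgue measure. A series $\sum_{\xi\in\mathbb Z^d}a_\xi e^{i\xi\cdot x}$ *converges spherically* at $x$ if its sums over $|\xi|\le R$ have a finite limit. In that case the terms
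$$C_R(x)=\sum_{|\xi|=R}a_\xi e^{i\xi\cdot x}$$
tend to $0$. The uniqueness theorems for this mode of convergence are due to Shapiro [Sh] and Cooke [Co] in the plane, and to Bourgain [B3] and Ash and Wang [AW] in higher dimensions. They depend on turning this pointwise information into the coefficient estimate
$$\sum_{|\xi|=R}|a_\xi|^2\to0\qquad(R\to\infty).\tag{1.1}$$
On the circle, the Cantor–Lebesgue theorem gives (1.1) as soon as $C_R\to0$ on a set of positive measure. The same is true in the plane.

**Theorem 1.1** (Cooke, Zygmund). *If $d=2$ and $C_R\to0$ on a set of positive measure, then (1.1) holds.*

Cooke [Co] assumed convergence almost everywhere, and Zygmund [Z] obtained the form stated. The underlying fact is the inequality $\|C_R\|_4\le C\|C_R\|_2$. In higher dimensions the following result [Cn] has been used instead.

**Theorem 1.2** (Connes). *If $C_R\to0$ at every point of a ball, then (1.1) holds.*

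The ball may be replaced by a set of full measure and second category, and this is the version used in [AW]. For $d\ge3$, as far as we know, even convergence almost everywhere was not known to suffice.

The obstacle has been the lack of a substitute for the $L^4$ inequality. Bourgain [B1] conjectured that $\|C_R\|_p\le C\|C_R\|_2$ for $p<2d/(d-2)$. The decoupling theorem of Bourgain and Demeter [BD] gives this for $p\le 2(d+1)/(d-1)$ with an extra factor $R^\varepsilon$, but any unbounded factor defeats the application to (1.1). Weak limits of the normalized measures $|C_R|^2dx$ are absolutely continuous (Bourgain; see [J]), but this does not exclude concentration on small, finely distributed sets. We know of no earlier bound independent of $R$ for any $p>2$ when $d\ge3$. Our main result is such a bound.

**Theorem 1.3.** *For each $d\ge2$ there are $p>2$ and $C$ such that $\|f\|_p\le C\|f\|_2$ for every trigonometric polynomial $f$ on $\mathbb T^d$ whose frequencies lie on a sphere.*

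It has the following consequence.

**Theorem 1.4.** *For every $E\subset\mathbb T^d$ of positive measure there is $C_E$ such that*
$$\|f\|_2\le C_E\int_E|f|$$
*for every trigonometric polynomial $f$ whose frequencies lie on a sphere.*

By Egorov's theorem, we obtain the Cantor–Lebesgue theorem in its classical form.

**Corollary 1.5.** *In every dimension, if $C_R\to0$ on a set of positive measure, then (1.1) holds.*

Since $|\xi|^2$ is an integer, (1.1) implies $\sum_{R/2\le|\xi|<R}|a_\xi|^2=o(R^2)$. This is the coefficient hypothesis of the theorem of Ash and Wang on Abel summability [AW, Theorem 1.4]. Their theorem therefore takes the following form. Here $f^*$ and $f_*$ are the upper and lower limits of $\sum a_\xi e^{i\xi\cdot x-|\xi|t}$ as $t\to0^+$, with real and imaginary parts taken separately.

**Corollary 1.6.** *Suppose that*

1. *the series converges spherically on a set of positive measure,*
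2. *$f^*$ and $f_*$ are finite everywhere, and*
3. *$\Re f_*$ and $\Im f_*$ are bounded below by an integrable function.*

*Then $f_*$ is integrable and the series is its Fourier series.*

The proof of Theorem 1.3 uses no arithmetic. A *polynomial* on $\mathbb R^d$ will be a finite sum $\sum c_\zeta e^{i\zeta\cdot z}$ with arbitrary real frequencies. Write $\mathbf M$ for the mean value over $\mathbb R^d$, and $\|F\|_r=(\mathbf M|F|^r)^{1/r}$. These norms are unchanged by invertible affine maps of the frequencies, so Theorem 1.3 is a special case of the next result.

**Theorem 1.7.** *For each $d\ge2$ there is $p>2$ with the following property. If $\Sigma\subset\mathbb R^d$ is a compact $C^2$ hypersurface whose second fundamental form is everywhere definite, then $\|f\|_p\le C_\Sigma\|f\|_2$ for all polynomials $f$ with frequencies in $\Sigma$.*

The proof also covers the whole paraboloid. It thus gives
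$$\|e^{it\Delta}g\|_{L^p(\mathbb T^{d})}\le C\|g\|_{L^2(\mathbb T^{d-1})},$$
a case of the periodic Strichartz conjecture of [B2]. Our exponent $p$ is close to $2$, and we do not reach the conjectured ranges.

Theorem 1.7 is proved in Sections 2 through 4, and Theorem 1.4 in Section 5. Several ingredients have predecessors.

- Induction through multilinear estimates comes from Bourgain and Guth [BG], and monotonicity under smoothing from Bennett, Carbery and Tao [BCT].
- Lemma 2.1 is related to the work of De Philippis and Rindler [DR] and Serre [Se], where differential constraints prevent concentration.
- Section 4 uses a discrete form of Eldan's stochastic localization [E], and orthogonality of squared moduli as in the high–low method [GMW].
- Section 5 uses the clustering of lattice points, as Connes did. Burq and Zhu [BZ] reduced observability from measurable sets to integrability bounds in the setting of the Schrödinger equation.

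## 2. Proof of Theorem 1.7

Put $n=d-1$. Write points as $z=(x,t)$ and frequencies as $\zeta=(v,\sigma)$, with $x,v\in\mathbb R^n$. *Almost periodic* means a uniform limit of polynomials.

The functions under consideration at any one time have frequencies in a finitely generated group. They are therefore continuous functions on a torus, and $\|\cdot\|_r$ is the $L^r$ norm there. By de Leeuw's transference theorem [dL], a multiplier satisfying Mikhlin's conditions is bounded in these norms for $1<r<\infty$. Homogeneous multipliers are given the value $0$ at the origin.

Fix a smooth function $\chi$ on $[0,\infty)$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For $j\in\mathbb Z$ set
$$\chi_j(\zeta)=\chi(2^j|\zeta|),\qquad\psi_j=\chi_j-\chi_{j+1},\qquad Q_j=\psi_j(D).$$
A *bump at scale $r$* is a kernel with $|K(z)|\le C_Ar^{-d}(1+|z|/r)^{-A}$ for every $A$. The Poisson integral of $F$ is $PF(z,y)$, $y>0$.

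Let $\epsilon_k=C_0^k\epsilon_0$ for $0\le k\le n$, where $C_0$ is large and $\epsilon_n$ is small, both depending only on $d$. Constants implied by $O(\cdot)$ and $\asymp$ depend only on $d$, and not on $C_0$ or $\epsilon_0$. Constants $C,c$ may also depend on $C_0$, $\epsilon_0$ and the exponent $q=p/2$.

We study the functions
$$f(x,t)=\sum_{\xi\in S}a_\xi e^{i(x\cdot\xi+t\phi(\xi))},\qquad \phi\in C^2(\mathbb R^n),\quad\|\nabla^2\phi-I\|\le\epsilon_0 ,\tag{2.1}$$
and call $S$ the frequency set of $f$. Each point of $\Sigma$ has a neighborhood which, after an affine map, lies in the graph of such a $\phi$. To see this, normalize the Hessian at that point and cut off the Taylor remainder. It therefore suffices to prove the inequality for (2.1).

Let $\Lambda=\Lambda_N$ be the least constant such that
$$\big\||f|^2\big\|_q\le\Lambda\|f\|_2^2$$
for all $f$ of the form (2.1) with $\#S\le N$. Then $1\le\Lambda_N\le N$. We must show that $\Lambda_N$ is bounded.

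Call $f$ *normalized* if $\#S\le N$, $\|f\|_2=1$, $S$ lies in the closed unit ball, $\phi(0)=0$ and $\nabla\phi(0)=0$. The spectrum of $|f|^2$ then satisfies
$$|\sigma|\le2|v|,\qquad|\zeta|\le4.\tag{2.2}$$
The substitution $\xi=\xi_0+r\xi^*$, together with a linear change of $z$, turns $|f|^2$ into $|f^*|^2$. Here $f^*$ has the form (2.1), with a phase that vanishes to second order at $0$. This change sends a frequency $(v,\sigma)$ to
$$v^*=v/r,\qquad\sigma^*=(\sigma-\nabla\phi(\xi_0)\cdot v)/r^2 .\tag{2.3}$$

For $0\le k\le n$, a *$k$-configuration* is a normalized $f$ together with nonzero, nonnegative polynomials $\rho_1,\dots,\rho_k$ such that
$$\mathbf M\rho_i\le1,\qquad\|\rho_i\|_q\le\Lambda,\qquad \operatorname{spec}\rho_i\subset\Gamma_i:=\{\zeta:|v_i|\le\epsilon_k|\zeta|\}.$$
Let
$$A_k=\sup\mathbf M\min(|f|^2,\rho_1,\dots,\rho_k)^q,$$
the supremum being over all $k$-configurations, and put $A_{n+1}=0$. By rescaling, $A_0=\Lambda^q$. We shall estimate $A_k$ in terms of $A_{k+1}$.

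Fix $k$ and write $\epsilon=\epsilon_k$ and $s=q/(k+1)$. Choose a partition of unity $m_0+\dots+m_k=1$ on $\mathbb R^d\setminus\{0\}$ by even, real, smooth functions, homogeneous of degree $0$. We require that $m_i$ vanish on $\Gamma_i$ for $i\ge1$, and that $|v_i|\le2\epsilon|\zeta|$ for $1\le i\le k$ on the support of $m_0$.

The first lemma, proved in Section 3, says that only the frequencies seen by $m_0$ can make $\rho_0,\dots,\rho_k$ large at the same place.

**Lemma 2.1.** *Let $q>1$ be sufficiently close to $1$, in terms of $d$. Let $\rho_0,\dots,\rho_k$ be nonzero, nonnegative and almost periodic, with $\operatorname{spec}\rho_i\subset\Gamma_i$ for $i\ge1$. Put*
$$u_i=P\rho_i,\qquad w=u_0^{s-2}u_1^s\cdots u_k^s,\qquad w_j=w(\cdot,2^j),\qquad \mathcal N(F)=\sum_j\mathbf M\big(w_j|Q_jF|^2\big).$$
*Then the following hold.*

1. $\displaystyle\mathbf M\prod_{i=0}^k\rho_i^s\le\prod_{i=0}^k(\mathbf M\rho_i)^s+C\,\mathcal N(m_0(D)\rho_0)$.
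2. *If $h$ is real and almost periodic with $|h|\le\rho_0$, then*
$$\mathcal N(h)+\mathcal N(m_0(D)h)\le C\|h\|_q^s\prod_{i\ge1}\|\rho_i\|_q^s.$$
3. *If each $K_j$ is a bump at scale $2^j$ with $\widehat K_j$ supported in $\operatorname{supp}\psi_j$, then for finite sums*
$$\mathcal N\Big(\sum_jK_j*F_j\Big)\le C\sum_j\mathbf M\big(w_j|F_j|^2\big).$$

On the part of the support of $m_0$ where $|\sigma|\le2|v|$, we have $|v_i|\le5\epsilon|v|$ for $i\le k$. If $k=n$, this part is empty. In any case, on the cone $|\sigma|\le 2|v|$ we can write $m_0$ as a finite sum of even, real, smooth multipliers $m$, homogeneous of degree $0$. Each $m$ is supported where
$$|\sigma|\le3|v|,\qquad v/|v|=\pm e+O(\epsilon),\tag{2.4}$$
for some unit vector $e\in\mathbb R^n$ orthogonal to the first $k$ axes. Fix this finite family. It is empty when $k=n$.

Given a normalized $f$ and such an $e$, a *$j$-pair* is a pair $(g',g'')$ of functions (2.1), with the same $\phi$ as $f$ and with unit $L^2$ norms, subject to the following condition. Their frequency sets are subsets of $S$ of diameter at most $\epsilon2^{-j}$, and
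$$\xi'-\xi''=\beta\,(e+O(\epsilon)),\qquad|\beta|\asymp2^{-j},\tag{2.5}$$
for all $\xi',\xi''$ in the respective convex hulls.

The second lemma, proved in Section 4, splits $m(D)|f|^2$ into a small function and a contribution from $j$-pairs of bounded total weight. Put $a=(q-1)/2$.

**Lemma 2.2.** *Let $f$ be normalized, let $m$ belong to the family above, and let $L\ge1$. There is a finite decomposition*
$$m(D)|f|^2=h+\sum_{j\ge-2}K_j*F_j ,$$
*where the $K_j$ are as in Lemma 2.1, $h$ is a real polynomial with $\|h\|_q\le CL^{-c}\Lambda$, and*
$$|F_j|^2\le C\big(P|f|^2(\cdot,2^j)\big)^{1-a}\int|g'|^{2a}|g''|^2\,d\nu_j(g',g'').$$
*Here $\nu_j$ is a positive measure on $j$-pairs, and the masses of the $\nu_j$ add up to at most $CL$.*

We now prove Theorem 1.7. Fix $q$ as in Lemma 2.1. Take a $k$-configuration and numbers $L\ge1$ and $0<\gamma<1$. Apply Lemma 2.2 to each multiplier $m$ of the family, obtaining functions $h_m$. Put
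$$h_0=\sum_m|h_m|+\gamma\sum_{i\ge1}\rho_i,\qquad\rho_0=|f|^2+h_0 .$$
Then $\|h_0\|_q\le C(L^{-c}+\gamma)\Lambda$ and $\mathbf M\rho_0\le1+\|h_0\|_q$. Also,
$$m_0(D)\rho_0=m_0(D)h_0+\sum_m\Big(h_m+\sum_jK_j*F_j\Big).$$
Since $\mathcal N^{1/2}$ is a seminorm, the three parts of Lemma 2.1 give
$$\mathbf M\min(|f|^2,\rho_1,\dots,\rho_k)^q\le C+C(L^{-c}+\gamma)^s\Lambda^q+C\sum_m\sum_j\mathbf M\big(w_j|F_j|^2\big).\tag{2.6}$$

Fix $m$ and $j$, and evaluate all Poisson integrals at height $2^j$. Let $\lambda=\min(u_1,\dots,u_k)$ if $k\ge1$, and $\lambda=u_0$ if $k=0$. We have $P|f|^2\le u_0$, and $u_i\le u_0/\gamma$ for $i\ge1$. Since $(k+1)s=q=1+2a$, it follows that
$$w_j\,(P|f|^2)^{1-a}\le u_0^{s-1-a}u_1^s\cdots u_k^s\le\gamma^{-1}\lambda^a .$$
Hence
$$\mathbf M\big(w_j|F_j|^2\big)\le C\gamma^{-1}\int\mathbf M\big(\lambda^a|g'|^{2a}|g''|^2\big)\,d\nu_j .$$
Each of $\lambda$, $|g'|^2$, $|g''|^2$ has $L^q$ norm at most $C\Lambda$. By Hölder's inequality,
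$$\mathbf M\big(\lambda^a|g'|^{2a}|g''|^2\big)\le C\Lambda^{q-a}\Big(\mathbf M\min(|g''|^2,u_1,\dots,u_k,|g'|^2)^q\Big)^{a/q}.\tag{2.7}$$

We claim that the mean on the right is at most $A_{k+1}$. Rescale by (2.3), with $\xi_0$ in the frequency set of $g''$ and $r=\epsilon2^{-j}\le1$. Then $g''$ becomes normalized. The functions $u_1,\dots,u_k,|g'|^2$ are nonnegative polynomials with means at most $1$ and $L^q$ norms at most $\Lambda$. Only their spectra remain to be checked.

Since $|\nabla\phi(\xi_0)|\le2$, every frequency satisfies $|\zeta|\le r(3|v^*|+r|\sigma^*|)$. Thus $|v_i|\le\epsilon|\zeta|$ implies $|v_i^*|\le4\epsilon|\zeta^*|$, which takes care of $u_1,\dots,u_k$.

A frequency of $|g'|^2$ satisfies $\sigma=\nabla\phi(\xi')\cdot v$ for some $\xi'$ in the convex hull of the frequency set of $g'$. By (2.1) and (2.5),
$$\nabla\phi(\xi')-\nabla\phi(\xi_0)=\beta(e+O(\epsilon)).$$
Hence $r\sigma^*=\beta(e+O(\epsilon))\cdot v^*$. Since $r/|\beta|=O(\epsilon)$, this gives $|e\cdot v^*|=O(\epsilon)|\zeta^*|$.

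Rotate $\mathbb R^n$, fixing the first $k$ axes, so that $e$ becomes the next axis. If $C_0$ is large enough, we now have a $(k+1)$-configuration. This proves the claim.

Combining (2.6), (2.7) and the bound on the masses of the $\nu_j$, we obtain
$$A_k\le C+C(L^{-c}+\gamma)^s\Lambda^q+C\gamma^{-1}L\,A_{k+1}^{a/q}\Lambda^{q-a}\qquad(0\le k\le n),$$
with constants independent of $N$, $L$ and $\gamma$.

Suppose that $\Lambda_N\to\infty$, and let $\alpha_k=\limsup_NA_k/\Lambda_N^q$. Then
$$\alpha_k\le C(L^{-c}+\gamma)^s+C\gamma^{-1}L\,\alpha_{k+1}^{a/q}.$$
If $\alpha_{k+1}=0$, we let $L\to\infty$ and $\gamma\to0$ and find that $\alpha_k=0$. Since $\alpha_{n+1}=0$, we get $\alpha_0=0$. But $A_0=\Lambda^q$, so $\alpha_0=1$. This contradiction shows that Lemmas 2.1 and 2.2 imply Theorem 1.7. ∎

## 3. Proof of Lemma 2.1

When $q=1$, the function $B=\prod u_i^s$ is superharmonic, and its Laplacian measures the differences between the logarithmic gradients of the $u_i$. When $q>1$, a term of the opposite sign appears, with coefficient about $q-1$. We show that the spectral hypotheses allow this term to be absorbed, apart from the contribution of $m_0$.

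Assume from the start that $q\le1+1/d$. Then $1/d\le s\le3/2$ and $ks\le1$. *The constants in (3.1)–(3.6) below do not depend on $q$.*

**Weighted estimates.** Comparison of Poisson kernels shows that the Poisson integral $u$ of a nonnegative function satisfies
$$u(z',y)\le C\Big(1+\frac{|z-z'|}y\Big)^{d+1}u(z,y),\qquad y|\nabla u|\le Cu,\tag{3.1}$$
and
$$(y/r)\,u(z,r)\le u(z,y)\le(r/y)^du(z,r)\qquad(y\le r).\tag{3.2}$$
Here $\nabla$ is the gradient in $(z,y)$.

Let $K$ be a bump at scale $r$, and let $\alpha=y/r$. We claim that
$$\mathbf M\big(w(\cdot,y)|K*F|^2\big)\le C\max(\alpha^{s-2},\alpha^{2d+1})\,\mathbf M\big(w(\cdot,r)|F|^2\big).\tag{3.3}$$
By the Cauchy–Schwarz inequality, it suffices to bound the convolution of $w(\cdot,y)$ with a nonnegative bump at scale $r$ by the stated multiple of $w(\cdot,r)$.

For $\alpha\ge1$, (3.2) gives $w(\cdot,y)\le\alpha^{2d+1}w(\cdot,r)$, and (3.1) finishes the estimate.

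For $\alpha\le1$, (3.2) gives $u_0(\cdot,y)^{s-2}\le\alpha^{s-2}u_0(\cdot,r)^{s-2}$. By (3.1), this factor can be taken outside the convolution, at the cost of changing the bump. The new bump is dominated by the Poisson kernel at height $r$. Since $ks\le1$, Hölder's inequality bounds the remaining convolution by
$$C\prod_{i\ge1}u_i(\cdot,y+r)^s\le C\prod_{i\ge1}u_i(\cdot,r)^s.$$
This proves (3.3).

Part 3 of the lemma follows at once from (3.3), because $Q_l(K_j*F_j)=0$ unless $|l-j|\le2$.

Define
$$\mathcal E(F)=\int_0^\infty\mathbf M\big(w|\nabla PF|^2\big)\,y\,dy .$$
We next show that
$$\mathcal E(F)\le C\mathcal N(F),\qquad\mathcal N(F)+\mathcal N(m_0(D)F)\le C\mathcal E(F).\tag{3.4}$$

With $\alpha=y2^{-j}$, the function $y\nabla PQ_jF(\cdot,y)$ equals $\alpha(1+\alpha)^{-2d-2}K*Q_jF$. Here $K$ is a vector-valued bump at scale $2^j$, uniformly in $y$. By (3.3), the norm of this function in $L^2(w(\cdot,y))$ is at most
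$$C\min(\alpha^{s/2},\alpha^{-1})\,\big(\mathbf M(w_j|Q_jF|^2)\big)^{1/2}.$$
Sum over $j$, apply the Cauchy–Schwarz inequality, and integrate against $dy/y$. This gives the first inequality in (3.4).

For $2^j\le y\le2^{j+1}$, both $Q_jF$ and $Q_jm_0(D)F$ are convolutions of $y\partial_yPF(\cdot,y)$ with bumps at scale $y$. Apply (3.3), integrate over this range of $y$, and sum over $j$. This gives the second inequality.

**Use of the spectra.** Put
$$X_i=\nabla u_i/u_i,\qquad\bar X=\frac1{k+1}\sum_{i=0}^kX_i,\qquad V=\sum_{i=0}^k|X_i-\bar X|^2,$$
and
$$\mathcal D=\int_0^\infty\mathbf M(BV)\,y\,dy,\qquad B=\prod_{i=0}^k u_i^s=wu_0^2 .$$

Fix $i\ge1$, an integer $j$, and a height $y\in[2^j,2^{j+1}]$. Let $K$ be the bump with Fourier transform $\psi_jm_ie^{y|\zeta|}$. At height $y$ we have $K*u_0=Q_jm_i(D)\rho_0$. We also have $K*u_i=0$, because $m_i$ vanishes on $\Gamma_i$. With $\varrho=u_0/u_i$, it follows that
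$$K*u_0(z)=\int K(z')\,u_i(z-z')\big(\varrho(z-z')-\varrho(z)\big)\,dz'.$$
Now $\nabla\varrho=\varrho\,(X_0-X_i)$ and $|X_0-X_i|^2\le2V$. Using (3.1), we get
$$|K*u_0(z)|\le Cu_0(z)\int\!\!\int_0^1K'(z')\,y\,V(z-\theta z')^{1/2}\,d\theta\,dz'$$
for another nonnegative bump $K'$ at scale $y$.

Square this inequality, multiply by $w(z)$, and apply the Cauchy–Schwarz inequality. By (3.1), we may replace $B(z)$ by $B(z-\theta z')$ at the cost of a power of $1+|z'|/y$, which $K'$ absorbs. Taking means gives
$$\mathbf M\big(w_j|Q_jm_i(D)\rho_0|^2\big)\le Cy^2\,\mathbf M(BV)(y).$$
Integrate against $dy/y$ and sum over $j$. The result is
$$\mathcal N(m_i(D)\rho_0)\le C\mathcal D\qquad(1\le i\le k).\tag{3.5}$$
Together with (3.4), this yields
$$\int_0^\infty\mathbf M\big(B|X_0|^2\big)\,y\,dy=\mathcal E(\rho_0)\le C\mathcal D+C\mathcal N(m_0(D)\rho_0).\tag{3.6}$$

**Green's formula.** Since the $u_i$ are harmonic, a direct computation gives
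$$\Delta B=B\big(q(q-1)|\bar X|^2-sV\big).\tag{3.7}$$
Also, $\mathbf M(\Delta B)=\partial_y^2\,\mathbf MB$.

As $y\to0$ or $y\to\infty$, each $y\nabla u_i$ tends to $0$ uniformly. With $y|\nabla u_i|\le Cu_i$, this shows that $y\,\partial_y\mathbf MB\to0$ at both ends. Integrating by parts, we obtain
$$\mathbf M\prod\rho_i^s-\prod(\mathbf M\rho_i)^s=\int_0^\infty\mathbf M(\Delta B)\,y\,dy,\tag{3.8}$$
as an improper integral. The analogous identity holds for $U^q$, where $U=\sum u_i$.

We first prove that, without any spectral hypothesis,
$$\mathcal D+\int_0^\infty\mathbf M\big(B|X_0|^2\big)\,y\,dy\le C\prod_{i=0}^k\|\rho_i\|_q^s .\tag{3.9}$$
The constant here depends on $q$.

By homogeneity we may assume that every $\|\rho_i\|_q=1$. The vector $X=\nabla U/U$ is a convex combination of the $X_i$, so $|X-\bar X|^2\le V$. Since $B\le U^q$,
$$\Delta U^q=q(q-1)U^q|X|^2\ge q(q-1)B|X|^2 .$$
If $2q(q-1)\le s/2$, this and (3.7) give
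$$\Delta(2U^q-B)\ge\tfrac s2BV.$$
Integrate the last two inequalities by Green's formula, and use $|X_0|^2\le C(|X|^2+V)$. This proves (3.9).

For part 2, write $h=h_+-h_-$. Since $Ph_\pm\le u_0$ and $s<2$, we have
$$w\le(Ph_\pm)^{s-2}u_1^s\cdots u_k^s$$
whenever $h_\pm\ne0$. Applying (3.9) to $(h_\pm,\rho_1,\dots,\rho_k)$ gives
$$\mathcal E(h_\pm)\le C\|h\|_q^s\prod_{i\ge1}\|\rho_i\|_q^s.$$
Part 2 now follows from (3.4).

For part 1, note that $|\bar X|^2\le2|X_0|^2+2V$, and that $\mathcal D<\infty$ by (3.9). By (3.6) and (3.7), the right side of (3.8) is at most
$$\big(C(q-1)-s\big)\mathcal D+C\mathcal N(m_0(D)\rho_0),$$
with $C$ independent of $q$. For $q$ close enough to $1$, the first term is nonpositive. This completes the proof. ∎

## 4. Proof of Lemma 2.2

We localize $f$ at random to smaller and smaller frequency balls. We stop when enough of its mass has been split in the direction $e$. The interactions that occur before stopping give the functions $F_j$. Those that remain give $h$, which is small because a given frequency is unlikely to occur in the stopped piece.

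**Random localization.** Fix a real $\theta\in C_c^\infty(\mathbb R^n)$, supported in the unit ball, with $\int\theta^2=1$. Put
$$\Phi(v)=\int\theta(\eta+v)\theta(\eta)\,d\eta.$$
This function is even, has compact support, and equals $1+O(|v|^2)$ near $0$. Let
$$r_j=R2^{-j},\qquad\pi_j(v)=\prod_{-2<i\le j}\Phi(v/r_i).$$
Choose the constant $R\ge1$ so large that $\pi_j(v)\ge1/2$ for $|v|\le2^{1-j}$. The functions $\pi_j(2^{-j}v)$ have derivatives bounded uniformly in $j$ on bounded sets.

Set $g_{-2}=f$. Suppose that $g_{j-1}$ has been chosen, with unit $L^2$ norm. Let $g^\eta$ be obtained from it by multiplying the coefficient at $\xi$ by
$$r_j^{-n/2}\theta\big((\xi-\eta)/r_j\big).$$
Then $\|g^\eta\|_2^2$ is a probability density in $\eta$. Choose $\eta_j$ according to this density, and put $g_j=g^{\eta_j}/\|g^{\eta_j}\|_2$.

The frequency sets $S_j$ of the $g_j$ decrease. They have diameter at most $2r_j$, and $S_j\subset B(\eta_j,r_j)$ for $j>-2$. Let $\mu_j$ be the probability measure on $S$ given by the squared moduli of the coefficients of $g_j$. By construction,
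$$\mathbb E\mu_j=\mu_{-2},\qquad\mathbb E\big[\,|g_j|^2\mid g_{j-1}\big]=\Phi(D_x/r_j)|g_{j-1}|^2 .\tag{4.1}$$
In particular, $\mathbb E|g_j|^2=\pi_j(D)|f|^2$. By (2.2), this is the convolution of $|f|^2$ with a bump at scale $2^j$. Therefore
$$\mathbb E|g_j|^2\le Cu(\cdot,2^j),\qquad u:=P|f|^2 .\tag{4.2}$$

**The stopping time.** Write $g_j=\sum_\alpha g_{j,\alpha}$, using a smooth partition of unity in $\xi$ formed from lattice translates of one function. Take the supports to have diameter at most $\epsilon2^{-j}$. At most $C$ of the pieces are nonzero. Each is the convolution of $g_j$, in $x$, with a bump in $\mathbb R^n$ at scale $2^j$. The Cauchy–Schwarz inequality, (4.2) and (3.1) give
$$\mathbb E\sum_\alpha|g_{j,\alpha}|^2\le Cu(\cdot,2^j).\tag{4.3}$$

Call $(\alpha,\alpha')$ *admissible* if $m\psi_j$ does not vanish identically on the spectrum of $g_{j,\alpha}\overline{g_{j,\alpha'}}$. In that case some difference $v$ of their frequencies satisfies $|v|\asymp2^{-j}$ and (2.4). The two pieces, once normalized, thus form a $j$-pair in either order. Put
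$$b_j=\sum_{(\alpha,\alpha')\text{ admissible}}\min\big(\|g_{j,\alpha}\|_2^2,\|g_{j,\alpha'}\|_2^2\big).$$
Then $b_j\le C$.

Choose $J$ so large that $2r_J$ is less than the distance between any two points of $S$. Then $|g_J|^2$ is constant. Let $\tau$ be the first $j$ for which $\sum_{i<j}b_i\ge L$, or $J$ if that is smaller. Thus
$$\sum_{j<\tau}b_j\le L+C\ \text{ always},\qquad\sum_{j<\tau}b_j\ge L\ \text{ if }\tau<J.\tag{4.4}$$

Let $Y_j=(m\chi_j/\pi_j)(D)|g_j|^2$. Then $Y_{-2}=m(D)|f|^2$ by (2.2), and $Y_J=0$. By (4.1), the conditional expectation of $Y_j-Y_{j+1}$ given the history up to time $j$ is $(m\psi_j/\pi_j)(D)|g_j|^2$. Summing up to time $\tau$ gives
$$m(D)|f|^2=h+\sum_jK_j*F_j,$$
where $\widehat K_j=m\psi_j/\pi_j$ and
$$h=\mathbb EY_\tau,\qquad F_j=\mathbb E\Big[1_{j<\tau}\sum_{(\alpha,\alpha')\text{ admissible}}g_{j,\alpha}\overline{g_{j,\alpha'}}\Big].$$
The $K_j$ are bumps of the required kind. The polynomial $h$ is real because the multipliers are real and even.

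**The functions $F_j$.** For an admissible pair, let $\mu'\ge\mu''$ be the squared norms of the two pieces, and let $g',g''$ be the corresponding normalized pieces. Define $\nu_j$ by
$$\int\Psi\,d\nu_j=\mathbb E\Big[1_{j<\tau}\sum\mu''\,\Psi(g',g'')\Big].$$
By (4.4), the masses of the $\nu_j$ add up to at most $L+C$.

We have $|F_j|\le\mathbb E\big[1_{j<\tau}\sum\sqrt{\mu'\mu''}\,|g'||g''|\big]$. The Cauchy–Schwarz inequality gives
$$|F_j|^2\le\mathbb E\Big[\sum\mu'|g'|^{2-2a}\Big]\int|g'|^{2a}|g''|^2\,d\nu_j .$$
By Hölder's inequality and (4.3), the first factor is at most
$$\Big(\mathbb E\sum\mu'|g'|^2\Big)^{1-a}\Big(\mathbb E\sum\mu'\Big)^a\le Cu(\cdot,2^j)^{1-a}.$$
This is the asserted bound for $F_j$.

**The function $h$.** Every frequency of $|g_\tau|^2$ satisfies $|\sigma-\nabla\phi(\eta_\tau)\cdot v|\le2r_\tau|v|$. Hence $h=\mathbb E\big[\Theta(D)|g_\tau|^2\big]$, where $\Theta$ is the random multiplier
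$$\Theta(\zeta)=1_{\tau<J}\;\frac{m\chi_\tau}{\pi_\tau}(\zeta)\;\chi\Big(\frac{|\sigma-\nabla\phi(\eta_\tau)\cdot v|}{2r_\tau|v|}\Big).$$
The factor $m\chi_\tau/\pi_\tau$ satisfies Mikhlin's conditions uniformly. After a linear change of variables, the last factor is the fixed smooth homogeneous multiplier $\chi(|\sigma|/|v|)$. So $\Theta(D)$ is bounded on $L^r$ for each $1<r<\infty$, with a deterministic bound.

We claim that
$$\mathbb P\big(\Theta(\zeta)\ne0\big)\le C/L\qquad\text{for every }\zeta.\tag{4.5}$$
We may assume that $m(\zeta)\ne0$. Consider the function
$$\ell(\xi)=(\nabla\phi(\xi)\cdot v-\sigma)/|v|,$$
which has Lipschitz constant at most $2$.

Suppose that $\Theta(\zeta)\ne0$. Then $\tau<J$ and $|\ell(\eta_\tau)|\le4r_\tau$. For $j<\tau$ we have $S_\tau\subset S_j$, and therefore $|\ell|\le7r_j$ on $S_j$.

On the other hand, let $\xi',\xi''$ be frequencies of the two pieces of an admissible pair at level $j$. By (2.1), (2.4) and (2.5),
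$$|\ell(\xi')-\ell(\xi'')|=|\beta|\,(1+O(\epsilon))\ge2c\,2^{-j}.$$
So at least one of the two pieces has its entire frequency set in
$$Z_j=\{\xi:c2^{-j}\le|\ell(\xi)|\le7r_j\}.$$
It follows that $b_j\le C\mu_j(Z_j)$ for all $j<\tau$.

The sets $Z_j$ are not random, and they have bounded overlap. By (4.4) and (4.1),
$$L\,\mathbb P\big(\Theta(\zeta)\ne0\big)\le C\sum_j\mathbb E\mu_j(Z_j)=C\sum_j\mu_{-2}(Z_j)\le C .$$
This proves (4.5).

Consider the linear operator $\mathcal TH=\mathbb E[\Theta(D)H]$, acting on random functions $H$. By Minkowski's inequality,
$$\|\mathcal TH\|_r\le C_r\big(\mathbb E\|H\|_r^r\big)^{1/r}\qquad(1<r<\infty).$$
For $r=2$, apply the Cauchy–Schwarz inequality and (4.5) to each Fourier coefficient. This improves the constant to $CL^{-1/2}$.

Interpolate between $r=2$ and $r=(1+q)/2$. The norm of $\mathcal T$ at the exponent $q$ is then at most $CL^{-c}$. Finally, $g_\tau$ has at most $N$ frequencies and unit $L^2$ norm, so $\||g_\tau|^2\|_q\le\Lambda$. Thus $\|h\|_q\le CL^{-c}\Lambda$, and the lemma is proved. ∎

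## 5. Proof of Theorem 1.4

Call a subset of $\mathbb Z^d$ *spherical* if it lies on a sphere. Its *dimension* is that of its affine hull. A set is *$R$-connected* if any two of its points are joined within the set by a chain of steps of length at most $R$.

**Lemma 5.1.** *For all $k$ and $R$ there is $\delta(k,R)$ with the following property. If a spherical set $S$ of dimension $k$ has an $R$-connected subset of dimension $k$, then $\operatorname{diam}S\le\delta(k,R)$.*

*Proof.* This is clear for $k=0$. For $k\ge1$, build up the connected subset one point at a time, keeping it connected, and stop when its dimension first reaches $k$. Call the resulting set $S'$.

Just before the last step we had an $R$-connected spherical set of dimension $k-1$. By induction, $\operatorname{diam}S'\le\delta(k-1,R)+R$. There are only finitely many such sets $S'$ up to translation. Each lies on exactly one sphere of its affine hull, and $S$ lies on that same sphere. ∎

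By Theorem 1.3, there are $q>1$ and $\Lambda$ such that $\||f|^2\|_q\le\Lambda\|f\|_2^2$ for all $f$ with spherical spectrum. Let $c_k$ be the infimum of $\int_E|f|^2$ over all such $f$ with $\|f\|_2=1$ and spectrum of dimension at most $k$. Clearly $c_0=|E|>0$.

Suppose that $c_{k-1}>0$. With $q'$ the exponent conjugate to $q$, choose a trigonometric polynomial $T$ such that
$$\|1_E-T\|_{q'}\le c_{k-1}/(4\Lambda).$$
Choose $R$ so that the spectrum of $T$ lies in $|\xi|\le R$. Let $\|f\|_2=1$, and let the spectrum $S$ of $f$ be spherical of dimension $k$. There are two cases.

*Case one: $\operatorname{diam}S\le\delta(k,R)$.* After multiplication by a character, $f$ lies in a fixed finite-dimensional space of trigonometric polynomials. A nonzero trigonometric polynomial vanishes only on a null set. By compactness, $\int_E|f|^2$ has a positive lower bound in this case.

*Case two: $\operatorname{diam}S>\delta(k,R)$.* Write $f=\sum f_l$ according to the $R$-connected components of $S$. By Lemma 5.1, each component has dimension less than $k$. The function
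$$G=|f|^2-\sum_l|f_l|^2$$
has no frequencies of length at most $R$, so $\int TG=0$. Also $\|G\|_q\le2\Lambda$. Therefore
$$\int_E|f|^2=\sum_l\int_E|f_l|^2+\int(1_E-T)\,G\ge c_{k-1}-\frac{c_{k-1}}2 .$$

Thus $c_k>0$, and by induction $c_d>0$. Finally, Hölder's inequality and Theorem 1.3 give, for some $0<\vartheta<1$,
$$c_d^{1/2}\|f\|_2\le\|f\|_{L^2(E)}\le\|f\|_{L^1(E)}^{\vartheta}\|f\|_{2q}^{1-\vartheta}\le C\|f\|_{L^1(E)}^{\vartheta}\|f\|_2^{1-\vartheta}.$$
Theorem 1.4 follows. ∎
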